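\documentclass[12pt]{amsart}
\usepackage[all]{xy}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{examp}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bfA}{\mathbf{A}}
\newcommand{\bfC}{\mathbf{C}}
\newcommand{\bfV}{\mathbf{V}}
\newcommand{\Proj}{\mathbf{Proj}}
\newcommand{\Sp}{\mathbb{S}\mathrm{pan}}
\newcommand{\Iso}{\operatorname{Iso}}
\newcommand{\co}{\colon}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Presheaves and Graded Isomorphisms]{Parameterized Presheaves and Graded
Isomorphisms of Leavitt Path Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the graded Isomorphism Conjecture for all countable graphs. If two
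Leavitt path algebras over fields are isomorphic as graded rings, then the graph
groupoids are isomorphic as graded groupoids. There is then a graded,
diagonal-preserving $*$-isomorphism over every commutative coefficient ring, and
a gauge-equivariant one between the graph $C^*$-algebras. We also prove the
corresponding statement for graded Morita equivalence. The proof turns the
invertible elements of a parameterized hom-presheaf into an endomorphism map in
the double category of spans. Along the way we construct a desingularization
which respects the grading. Finally, we show that two finite graphs with stably
isomorphic $C^*$-algebras may have Leavitt path algebras which are not Morita
equivalent over any field.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A directed graph $E$ gives rise to a topological groupoid $G_E$, a $C^*$-algebra
$C^*(E)$, and for each field $k$ a Leavitt path algebra $L_k(E)$. Path length
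equips all three with a $\bbZ$-grading, which on $C^*(E)$ is expressed by the
gauge action. The groupoid determines the two algebras, and much of the subject
is concerned with how much is lost in passing to them. In 2011, Abrams and
Tomforde \cite{AT} conjectured that a ring isomorphism of complex Leavitt path
algebras forces an isomorphism of the $C^*$-algebras. The graded version of their
{\em Isomorphism Conjecture}, in the strong form considered by Hazrat and Va\v s
\cite{HV}, predicts that Leavitt path algebras which are isomorphic as graded
rings are isomorphic as graded $*$-algebras.

The expected route to the graded conjecture went through $K$-theory. Hazrat
\cite{Hazrat} had proposed the graded Grothendieck group as a complete invariant,
and classification by this group gave the conjecture for certain graphs whose
cycles have no exits \cite{HV} and for certain graphs with disjoint cycles
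\cite{Vas}. See Corti\~nas--Hazrat \cite{CH} for a survey. In general this route
is now closed. Bilich and Dor-On \cite{BD} have recently proved that, for finite
adjacency matrices, graded Morita equivalence is the same as strong shift
equivalence, so that the examples of Kim and Roush \cite{KR} refute Hazrat's
conjecture. Their criterion does not extend to infinite graphs, where a graded
isomorphism need not even imply shift equivalence (Example~\ref{exa:debruijn}).
For arbitrary graphs it was known that the groupoid can be recovered from the
graded ring {\em together with its diagonal subring}, see
Ara--Bosa--Hazrat--Sims \cite{ABHS} and Carlsen--Rout \cite{CRalg}.

Our main result, Theorem~\ref{thm:main}, says that the diagonal is superfluous:
{\em for arbitrary countable graphs, $L_k(E)$ and $L_k(F)$ are isomorphic as
graded rings if and only if $G_E$ and $G_F$ are isomorphic as graded groupoids.}
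Sinks, infinite emitters and infinitely many vertices are all allowed, and the
isomorphism need not be linear. The graded Isomorphism Conjecture for countable
graphs follows, and so does the independence of graded isomorphism from the
field. Theorem~\ref{thm:morita} is the analogue for graded Morita equivalence.
For finite graphs without sinks or sources, that analogue is a reformulation of
the theorem of Bilich and Dor-On.

The method has parallels in the paper of Fiore, Gambino and Kock \cite{FGK} on double
adjunctions. They stress that in the presence of a second direction of
composition, hom-presheaves should not be represented one object at a time. One
should study a single parameterized presheaf, together with the way the second
direction acts on it. They also treat graphs as endomorphisms in the double
category $\Sp$ of spans, where a horizontal endomorphism map extends to the free
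monad, that is, to paths. We need none of their theorems as a black box, but we use their language, and these
two ideas resemble the two halves of our proof.

A graded isomorphism yields two presentations $I$ and $J$ of one category $\bfA$
with a shift $T$. Each object presented by $I$ can be represented in terms of
$J$, but there is no uniform bound on the shift required, and the representing
isomorphisms are linear maps with no combinatorial meaning. We therefore keep
{\em all} invertible elements of the presheaves $\bfA(I-,T^{-n}J-)$ at once. The
two graphs act on these elements by commuting functors, and passing to
indecomposable objects turns the functors into a horizontal endomorphism map in
$\Sp$. Extended to paths, this map tiles the quadrant. Far to the right a tiling
spells a path in one graph, far down it spells a path in the other, and this
correspondence identifies the groupoids.

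Several ingredients have well-known antecedents. Tilings built from commuting
matrices occur in Nasu's textile systems \cite{Nasu} and in the rank-two graphs of
Kumjian and Pask \cite{KP}, and interpolating between two presentations of a
shift goes back to Williams \cite{Williams}. Shift equivalences with coherence
conditions were studied by Carlsen--Dor-On--Eilers \cite{CDE},
Abrams--Ruiz--Tomforde \cite{ART} and Brix--Dor-On--Hazrat--Ruiz \cite{BDHR}.
Proposition~\ref{prop:charts} is Elliott's back-and-forth argument \cite{Elliott}.

Our second result concerns the ungraded theory. Eilers, Restorff, Ruiz and
S{\o}rensen \cite{ERRS} classified unital graph $C^*$-algebras by filtered
$K$-theory, and the analogous classification of Leavitt path algebras is recorded
as conjectural in \cite{CH}. Theorem~\ref{thm:ungraded} shows that over every
field the two classifications differ, already for graphs with three vertices. The
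obstruction is a boundedness property of a free monad. These algebras are not
simple, and we do not settle the classification question for simple Leavitt path
algebras.

\smallskip
\noindent{\bf Outline of the paper.} Section~\ref{sec:notation} fixes notation.
In Section~\ref{sec:presheaf} we introduce presentations and study the invertible
elements of the hom-presheaf. Section~\ref{sec:charts} compares the groupoids of
charts, which are disjoint unions of cylinder sets. In Section~\ref{sec:bridges}
we construct the endomorphism map and analyze its tilings.
Section~\ref{sec:desing} removes sinks and infinite emitters.
Sections~\ref{sec:main} and~\ref{sec:ungraded} contain the graded and the
ungraded results, respectively.

\section{Notational Conventions}\label{sec:notation}

A {\em graph} $E$ is a span $E^0\xleftarrow{s}E^1\xrightarrow{r}E^0$. Graphs named
$E$ or $F$ are countable. A vertex is {\em singular} if it emits no edges or
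infinitely many, and a graph is {\em regular} if it has no singular vertices.
Paths are written from left to right, vertices are paths of length zero, and
$0\in\bbN$. We write $vE^\infty$ for the infinite paths starting at $v$, and
$\sigma$ for the operation which deletes the first edge of a path.

For a commutative unital ring $R$, the algebra $L_R(E)$ is generated by orthogonal
idempotents $v\in E^0$ and elements $e=s(e)\,e\,r(e)$ and $e^*=r(e)\,e^*s(e)$ for
$e\in E^1$, subject to
\[
e^*f=\delta_{e,f}\,r(e),\qquad v=\sum_{s(e)=v}ee^*\quad(v\text{ not singular}).
\]
It is spanned by the elements $\mu\nu^*$ with $r(\mu)=r(\nu)$, and $\mu\nu^*$ has
degree $|\mu|-|\nu|$. The {\em diagonal} is the span of the $\mu\mu^*$. An
involution on $R$ makes $L_R(E)$ a $*$-algebra.

For $L=L_k(E)$, let $\Proj(L)$ be the category of direct summands of finite sums
of shifts of the graded right modules $vL$, with maps of degree zero. It has the
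automorphism $T$ given by $(TM)_i=M_{i+1}$. A {\em graded Morita equivalence} is
an additive equivalence between such categories which commutes with $T$ up to
natural isomorphism. Equivalently, one may use all unital graded modules, among
which these are the finitely generated projectives.

The {\em boundary path space} $\partial E$ consists of the infinite paths and the
finite paths ending at a singular vertex. The groupoid $G_E$ consists of the
triples $(\mu z,|\mu|-|\nu|,\nu z)$ with $z\in\partial E$. Its product is
$(x,d,y)(y,d',y')=(x,d+d',y')$, and it is graded by the middle entry. A basis of
compact open sets is obtained by fixing $\mu$ and $\nu$ and letting $z$ range over
the boundary paths from $r(\mu)=r(\nu)$ which do not begin with an edge in a given
finite set. Isomorphisms of graded groupoids are understood to be homeomorphisms
preserving the degree.

We use the standard isomorphism
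\begin{equation}\label{equ:steinberg}
L_R(E)\cong A_R(G_E)
\end{equation}
with the convolution algebra of locally constant, compactly supported $R$-valued
functions, see Clark--Sims \cite{CS}. It sends $\mu\nu^*$ to the characteristic
function of $\{(\mu z,|\mu|-|\nu|,\nu z)\}$, preserves the grading and the
involution, and carries the diagonal onto the functions supported on the units.

\section{Presentations and the Parameterized Hom-Presheaf}\label{sec:presheaf}

In this section and the next two, $E$ and $F$ are regular graphs.

Given a field $k$, let $\bfV_E$ be the category of $E^0$-graded $k$-vector spaces
of finite total dimension, and let $k_v$ be the simple object at $v$. The graph
defines an endofunctor $X$ of $\bfV_E$ by
$(XV)_{v}=\bigoplus_{r(e)=v}V_{s(e)}$, so that
$Xk_v=\bigoplus_{s(e)=v}k_{r(e)}$.

\begin{defn}\label{def:presentation}
Let $\bfA$ be an additive category with an additive automorphism $T$. A
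{\em presentation} of $\bfA$ by $E$ is a faithful additive functor
$I\co\bfV_E\to\bfA$ with a natural isomorphism $\xi\co TI\Rightarrow IX$ satisfying
the following conditions. Here $\xi^n\co T^nI\Rightarrow IX^n$ is the iterate of
$\xi$.
\begin{enumerate}
\item For each object $M$ there are $n\geq0$ and $V$ with $T^nM\cong IV$.
\item For each $\gamma\co IV\to IV'$ there are $n\geq0$ and a {\em lift}
$f\co X^nV\to X^nV'$, meaning that
$If\circ\xi^n_V=\xi^n_{V'}\circ T^n\gamma$.
\end{enumerate}
\end{defn}

In both conditions $n$ may be increased. If $\gamma$ is invertible, we may lift
$\gamma$ and $\gamma^{-1}$ with the same $n$, and the lifts are mutually inverse
since $I$ is faithful. A presentation can be transported along any additive
equivalence which commutes with $T$ up to natural isomorphism.

\begin{examp}[cf.\ Smith \cite{Smith}]\label{exa:presentation}
Let $L=L_k(E)$. Then $\Proj(L)$ is presented by
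$IV=\bigoplus_vV_v\otimes_kvL$, with
\[
\xi\co T(vL)\to\bigoplus_{s(e)=v}r(e)L,\qquad x\mapsto(e^*x)_e .
\]
The inverse of $\xi$ is $(y_e)_e\mapsto\sum ey_e$, and $I$ is faithful because
$v\neq0$ in $L$. A map $vL\to v'L$ is left multiplication by a linear combination
of elements $\mu\nu^*$ with $|\mu|=|\nu|$. Since $E$ is regular, we can make all
these lengths equal to any sufficiently large $n$, and then each $\mu\nu^*$ lifts
to a matrix unit. This gives (ii). For (i), if $n$ is large then $T^nM$ is the
image of an idempotent on some $IV$. The idempotent lifts to an idempotent in
$\bfV_E$, which splits.
\end{examp}

Write $\Iso(\bfA)$ for the monoid of isomorphism classes of objects of $\bfA$. The
definition immediately gives the following.

\begin{lem}\label{lem:monoid}
Each element of $\Iso(\bfA)$ has the form $[T^{-n}IV]$ for all large $n$. We have
$[T^{-n}IV]=[T^{-n}IV']$ if and only if $X^iV\cong X^iV'$ for some $i$. In
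particular $\Iso(\bfA)$ is cancellative. \qed
\end{lem}

Now suppose $\bfA$ has a presentation $(I,\xi)$ by $E$ and also a presentation
$(J,\zeta)$ by $F$, possibly over another field. We write $Y$ for the endofunctor
of $\bfV_F$, so that $\zeta\co TJ\Rightarrow JY$. The sets $\bfA(IV,T^{-n}JW)$ form
a presheaf on $\bfV_E$ parameterized by $\bfV_F$ and $n\in\bbZ$. We collect its
invertible elements.

\begin{defn}
The category $\bfC_n$ has as objects the triples $(V,W,\theta)$ in which
$\theta\co IV\to T^{-n}JW$ is an isomorphism. A morphism to $(V',W',\theta')$ is a
pair $(f\co V\to V',\ g\co W\to W')$ with
$\theta'\circ If=T^{-n}Jg\circ\theta$. We define additive functors
\begin{align*}
P\co\bfC_n&\to\bfC_{n+1},&P(V,W,\theta)&=(V,\ YW,\ T^{-n-1}\zeta_W\circ\theta),\\
Q\co\bfC_n&\to\bfC_{n-1},&Q(V,W,\theta)&=(XV,\ W,\ T\theta\circ\xi_V^{-1}).
\end{align*}
\end{defn}

The functors $P$ and $Q$ commute, since both composites send $(V,W,\theta)$ to
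$(XV,YW,T^{-n}\zeta_W\circ T\theta\circ\xi_V^{-1})$. By faithfulness, an object of
$\bfC_n$ is zero as soon as $V$ or $W$ is zero.

\begin{lem}\label{lem:KS}
Every object of $\bfC_n$ is a finite direct sum of indecomposable objects, and the
multiplicities are uniquely determined.
\end{lem}
\begin{proof}
Existence follows by induction on $\dim V$. Let $(f,g)$ be an endomorphism of
$(V,W,\theta)$. Take the Fitting decompositions $V=V'\oplus V''$ and
$W=W'\oplus W''$, with $f$ and $g$ nilpotent on the first summands and invertible
on the second. A map intertwining a nilpotent endomorphism with an invertible one
is zero. Hence $\theta$ is diagonal for these decompositions, and $(V,W,\theta)$
splits accordingly. Every endomorphism of an indecomposable object is therefore
nilpotent or invertible. Its endomorphism ring is thus local, and the
Krull--Schmidt theorem gives uniqueness.
\end{proof}

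The next lemma takes the place of the uniqueness of representing objects.

\begin{lem}\label{lem:unique}
Let $c=(V,W,\theta)$ and $c'=(V',W',\theta')$ be objects of $\bfC_n$. If
$V\cong V'$, then $P^ic\cong P^ic'$ for all large $i$. If $W\cong W'$, then
$Q^ic\cong Q^ic'$ for all large $i$.
\end{lem}
\begin{proof}
Given an isomorphism $f\co V\to V'$, lift the isomorphism
$T^n(\theta'\circ If\circ\theta^{-1})\co JW\to JW'$ to an isomorphism
$g\co Y^iW\to Y^iW'$. The structure map of $P^ic$ is
$T^{-n-i}\zeta^i_W\circ\theta$, so the equation defining a lift says that $(f,g)$
is a morphism $P^ic\to P^ic'$. Given instead an isomorphism $g\co W\to W'$, lift
$\theta'^{-1}\circ T^{-n}Jg\circ\theta$ to an isomorphism $f\co X^iV\to X^iV'$. The
structure map of $Q^ic$ is $T^i\theta\circ(\xi^i_V)^{-1}$, so $(f,g)$ is a morphism
$Q^ic\to Q^ic'$.
\end{proof}

\section{Charts and Their Groupoids}\label{sec:charts}

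\begin{defn}
A {\em chart} over $E$ is a family of vertices $v_u$ and integers $m_u$, called
{\em offsets}, indexed by the elements $u$ of some set. Its space is
\[
\Omega=\coprod_u\ \{u\}\times v_uE^\infty,
\]
and the summands are its {\em pieces}. We write $p\co\Omega\to E^\infty$ for the
projection and $m\co\Omega\to\bbZ$ for the offset. A path $\mu$ from $v_u$
determines the {\em cell} $\{(u,\mu z)\}$, with {\em type} $r(\mu)$ and
{\em depth} $m_u+|\mu|$.

The graded groupoid $G(\Omega)$ is the union over $a,b\geq0$ of the sets
\[
G_{a,b}=\{(x,\ a+m(x)-b-m(y),\ y)\mid\sigma^ap(x)=\sigma^bp(y)\}.
\]
Each $G_{a,b}$ is open and has the topology induced from $\Omega\times\Omega$.
\end{defn}

Equivalently, two cells of the same type and of depths $n$ and $n'$ determine a
basic open set $\{((u,\mu z),n-n',(u',\nu z))\}$. If every vertex occurs once, with
offset zero, then $G(\Omega)=G_E$.

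Fix a presentation $I$ of $\bfA$ by $E$. For all large $n$, a compact open set
$K\subseteq\Omega$ is uniquely a finite disjoint union of cells of depth $n$. Let
$V_n(K)\in\bfV_E$ have these cells as a basis, graded by type. Then
$V_{n+1}(K)\cong XV_n(K)$, so the class
\[
[K]:=[T^{-n}IV_n(K)]\in\Iso(\bfA)
\]
does not depend on $n$. It is additive on disjoint unions. The {\em scale} of
$\Omega$ is the set of all such classes.

\begin{prop}\label{prop:charts}
The scale of a chart consists of the summands of the finite sums
$\sum_{u\in S}[T^{-m_u}Ik_{v_u}]$. If two charts $\Omega$ and $\Omega'$ over $E$
have countably many pieces and the same scale, then $G(\Omega)\cong G(\Omega')$ as
graded groupoids. The isomorphism preserves the classes of compact open sets of
units.
\end{prop}
\begin{proof}
Suppose $[K]=\alpha+\beta$. By Lemma~\ref{lem:monoid}, for large $n$ we have
$V_n(K)\cong V\oplus V'$ with $\alpha=[T^{-n}IV]$ and $\beta=[T^{-n}IV']$. Sorting
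the cells accordingly splits $K$ into two compact open sets of classes $\alpha$
and $\beta$. This proves the first assertion.

Call a homeomorphism an {\em exchange} if it is locally of the form
$(u,\mu z)\mapsto(u',\mu'z)$ for cells of equal type and equal depth. Exchanges
preserve classes. Conversely, if $[K]=[K']$, then $V_n(K)\cong V_n(K')$ for large
$n$, and matching the cells gives an exchange $K\to K'$.

Let $h\co K\to K'$ be an exchange between compact open subsets of $\Omega$ and
$\Omega'$, and let $K_1\supseteq K$ be compact open. We claim that $h$ extends to
$K_1$. Some compact open subset of $\Omega'$ has class $[K_1]$. Let $K_2'$ be its
union with $K'$, so that $[K_2']=[K_1]+\beta$ for some $\beta$. Cancelling
$[K]=[K']$ gives
\[
[K_2'\setminus K']=[K_1\setminus K]+\beta .
\]
By the preceding paragraphs there is an exchange from $K_1\setminus K$ onto a
compact open subset of $K_2'\setminus K'$, which proves the claim.

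Starting from the empty map and extending alternately $h$ and $h^{-1}$, we exhaust
both charts and obtain an exchange $h\co\Omega\to\Omega'$. The map
$(x,d,y)\mapsto(hx,d,hy)$ and its inverse carry sufficiently small basic open sets
onto basic open sets, so this map is the required isomorphism.
\end{proof}

\section{Endomorphism Maps in $\Sp$ and Their Tilings}\label{sec:bridges}

Let $P$ and $Q$ be graphs on the same vertex set $\Sigma$. In the terminology of
\cite[Sections 7 and 8]{FGK}, a horizontal endomorphism map
$(Q,\phi)\co(\Sigma,P)\to(\Sigma,P)$ in $\Sp$ is a function $\phi$ which replaces a
$Q$-edge followed by a $P$-edge with a $P$-edge followed by a $Q$-edge, keeping the
endpoints. We assume that $\phi$ is bijective, and we draw each instance of it as a
{\em tile} with {\em corner} $c$:
\[
\xymatrix{c\ar[r]^{P}\ar[d]_{Q}\ar@{}[dr]|{\phi}&\cdot\ar[d]^{Q}\\
\cdot\ar[r]_{P}&\cdot}
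\]
A composable pair of top and right sides belongs to exactly one tile, and so does a
composable pair of left and bottom sides.

\begin{defn}\label{def:bridge}
A {\em bridge} from $E$ to $F$ consists of such data $(\Sigma,P,Q,\phi)$, with $P$
and $Q$ regular, and a {\em level} function $\ell\co\Sigma\to\bbZ$ which goes up by
one along $P$-edges and down by one along $Q$-edges. It is equipped with the
following structure.
\begin{enumerate}
\item There are distinct vertices $c_{v,i}$ of level $i$, for $v\in E^0$ and
$i\geq i_0(v)$. The vertex $c_{v,i}$ emits exactly one $P$-edge, which ends at
$c_{v,i+1}$.
\item There are integers $i_1(v)\geq i_0(v)$ such that for $i\geq i_1(v)$ the
$Q$-edges from $c_{v,i}$ are labelled bijectively by the edges $e\in s^{-1}(v)$.
The edge labelled $e$ ends at $c_{r(e),i-1}$. In each tile with corner $c_{v,i}$
the left and right sides have the same label. We call these vertices
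{\em settled}.
\item For each $c\in\Sigma$, all sufficiently long $P$-paths from $c$ end at
settled vertices.
\item The same holds with $(E,P,Q,\ell)$ replaced by $(F,Q,P,-\ell)$ and with the
tiles transposed. The distinguished vertices are written $d_{w,i}$ and have level
$-i$.
\end{enumerate}
\end{defn}

By (i) and (iii), only finitely many infinite $P$-paths start at a given vertex.
Each of them eventually follows $c_{v,i},c_{v,i+1},\dots$ for a unique $v\in E^0$,
which we call its {\em type}. Likewise every infinite $Q$-path has a type in $F^0$.

\begin{prop}\label{prop:bridge}
Suppose $\bfA$ has presentations by $E$ and $F$. Then there is a bridge from $E$ to
$F$ whose vertices of level $n$ are the isomorphism classes of indecomposable
objects of $\bfC_n$. The first component of $c_{v,i}$ is $k_v$, and exactly
$\dim W_w$ infinite $Q$-paths of type $w$ start at the vertex $(V,W,\theta)$.
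\end{prop}
\begin{proof}
Let the number of $P$-edges from $c$ to $c'$ be the multiplicity of $c'$ in $Pc$,
and similarly for $Q$. These graphs are well defined by Lemma~\ref{lem:KS}. They
are regular because $P$ and $Q$ send nonzero objects to nonzero objects.

By Definition~\ref{def:presentation}(i), for each $v$ some category
$\bfC_{i_0(v)}$ contains an object with first component $k_v$. Let $c_{v,i}$ be its
image under $P^{i-i_0(v)}$. This object still has first component $k_v$, so it is
indecomposable, and condition (i) holds. For any $c=(V,W,\theta)\in\bfC_n$,
Lemma~\ref{lem:unique} gives
\begin{equation}\label{equ:attract}
P^ic\cong\bigoplus_v c_{v,n+i}^{\oplus\dim V_v}\qquad\text{for all large }i.
\end{equation}
Apply this to $c=Qc_{v,i_0(v)}$. Since $P$ and $Q$ commute, we obtain
\[
Qc_{v,i}\cong\bigoplus_{s(e)=v}c_{r(e),i-1}
\]
for all $i$ from some $i_1(v)$ on, and we take $i_1(v)>0$. Label the $Q$-edges from
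these vertices accordingly. Condition (iii) follows from \eqref{equ:attract}. The
vertices $d_{w,i}$ and their labels are constructed symmetrically, again with
positive thresholds. The analogue of \eqref{equ:attract} for $Q$ gives the asserted
number of infinite $Q$-paths.

It remains to choose $\phi$, which can be done separately for each corner $c$.
Since the functors commute, for each $c'$ the two kinds of two-edge paths from $c$
to $c'$ are equal in number. At a settled corner $c_{v,i}$, both kinds of paths are
indexed by the labels $e\in s^{-1}(v)$, and both paths with label $e$ end at
$c_{r(e),i}$. We match the paths with equal labels, and do the same at the settled
corners $d_{w,i}$. The two prescriptions do not conflict, since the first concerns
positive levels and the second negative levels. At every other corner we choose any
bijection preserving endpoints.
\end{proof}

Given a bridge, let $\Omega$ be the space of tilings of the quadrant extending to
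the right and downwards, in which adjacent tiles have the same common side. It
carries the product topology. Let $\sigma_P$ delete the first column of a tiling
and $\sigma_Q$ the first row. We write $\Omega_c$ for the tilings with corner $c$,
and $\ell(x)$ for the level of the corner of $x$.

\begin{prop}\label{prop:tilings}
The space $\Omega$ is a chart in two ways.
\begin{enumerate}
\item It is a chart over $E$, with one piece for each infinite $P$-path $u$. The
piece consists of the tilings with top boundary $u$, its vertex is the type of $u$,
and its offset is $0$.
\item It is a chart over $F$, with one piece for each infinite $Q$-path $u$. The
piece consists of the tilings with left boundary $u$, its vertex is the type of
$u$, and its offset is the level of the initial vertex of $u$.
\end{enumerate}
The two charts have the same graded topological groupoid.
\end{prop}
\begin{proof}
Let $u$ be an infinite $P$-path of type $v$, and consider single rows of tiles with
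top boundary $u$. Fix a settled vertex on $u$. The $Q$-edge below it has a label
$e\in s^{-1}(v)$, and each label occurs for exactly one row. Indeed, to the right
of that vertex the tiles must be the ones with label $e$, and these fit together.
To the left, the row is obtained by transporting the $Q$-edge backwards along $u$
with $\phi^{-1}$. (This is the extension of an endomorphism map to paths used in
\cite[Section 8]{FGK}.) The bottom boundary of the row has type $r(e)$.

Repeating this row after row gives a bijection from $vE^\infty$ to the set
$\Omega^u$ of tilings with top boundary $u$. The first $n$ edges determine the
first $n$ rows, so the bijection is continuous, and it is a homeomorphism by
compactness. The set $\Omega^u$ is open, because finitely many edges distinguish
$u$ from the other infinite $P$-paths with the same initial vertex. This proves
(i), and (ii) is its transpose. The projection $p\co\Omega\to E^\infty$ records
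the eventual label of each row, whence
\[
p\sigma_P=p,\qquad p\sigma_Q=\sigma p .
\]

If $p(x)=p(y)$, then the top boundaries of $x$ and $y$ have the same type $v$. For
suitable $a'$ and $b'$, the tilings $\sigma_P^{a'}x$ and $\sigma_P^{b'}y$ therefore
have the same corner $c_{v,i}$. They then have the same top boundary and the same
image under $p$, so they are equal. It follows that the groupoid of the first chart
is the union of the sets
\[
H_{a,a',b,b'}=\{(x,a-b,y)\mid
\sigma_Q^a\sigma_P^{a'}x=\sigma_Q^b\sigma_P^{b'}y\}.
\]
Each of these is open in $G_{a,b}$. For on $G_{a,b}$ the two tilings being compared
have the same image under $p$, so they are equal if and only if they lie in the
same piece, and this is an open condition. Thus the sets $H_{a,a',b,b'}$ form an
open cover of the groupoid, and each has the topology induced from
$\Omega\times\Omega$.

By transposition the same description holds for the second chart, except that the
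degree $a-b$ is replaced by $a'+\ell(x)-b'-\ell(y)$. Comparing levels in the
equation defining $H_{a,a',b,b'}$ gives $\ell(x)+a'-a=\ell(y)+b'-b$, so the two
degrees agree.
\end{proof}

\section{Graded Desingularization}\label{sec:desing}

The desingularization of Drinen and Tomforde \cite{DT} replaces the $n$-th edge of
an infinite emitter by a path of length $n$, which changes the grading. We also
postpone the $n$-th edge, but make up for the delay by reading several edges in one
step.

\begin{prop}\label{prop:desing}
For every countable graph $E$ there is a countable regular graph $\wt E$, with
$E^0\subseteq\wt E^0$, which has the following properties.
\begin{enumerate}
\item Let $U_E$ be the chart over $\wt E$ with one piece of offset $0$ for each
$v\in E^0$. Then $G_E\cong G(U_E)$ as graded groupoids.
\item For every field $k$ there is a graded Morita equivalence from $L_k(E)$ to
$L_k(\wt E)$ sending $vL_k(E)$ to $vL_k(\wt E)$ for all $v\in E^0$.
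\end{enumerate}
\end{prop}
\begin{proof}
Choose a function $\kappa\co E^1\to\{1,2,\dots\}$ which is finite-to-one on each
set $s^{-1}(v)$. Call a path $e_1\cdots e_t$ {\em $n$-visible} if
$\kappa(e_j)+j-1\leq n$ for all $j$. Such a path has length at most $n$, and only
finitely many of them start at a given vertex. For $|\mu|\leq n$ we have
\begin{equation}\label{equ:visible}
\mu\lambda\text{ is $n$-visible}\iff
\mu\text{ is $n$-visible and }\lambda\text{ is $(n-|\mu|)$-visible}.
\end{equation}
For $i\geq0$ let $Z_{v,i}$ be the compact open set of boundary paths from $v$ which
do not begin with an edge $e$ having $\kappa(e)\leq i$. Splitting off the longest
$(i+1)$-visible prefix gives a finite partition
\begin{equation}\label{equ:partition}
Z_{v,i}=\coprod_\lambda\lambda\,Z_{r(\lambda),\,i+1-|\lambda|}.
\end{equation}
Here $\lambda$ runs over the $(i+1)$-visible paths from $v$ which have length zero
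or begin with an edge $e$ having $\kappa(e)=i+1$.

The vertices of $\wt E$ are the pairs $(v,i)$ with $Z_{v,i}\neq\emptyset$, and we
identify $v$ with $(v,0)$. Each nonempty term of \eqref{equ:partition} gives one
edge from $(v,i)$ to $(r(\lambda),i+1-|\lambda|)$. This graph is countable and
regular.

On $Z=\coprod_{(v,i)}Z_{v,i}\times\{i\}$ define
$\rho(\lambda z,i)=(z,i+1-|\lambda|)$, with $\lambda$ as in \eqref{equ:partition}.
By \eqref{equ:visible} and induction,
\begin{equation}\label{equ:rho}
\rho^n(z,i)=(\sigma^tz,\ i+n-t),
\end{equation}
where $t$ is the length of the longest $(i+n)$-visible prefix of $z$. Recording the
terms of \eqref{equ:partition} visited by an orbit gives a continuous map
$h\co Z\to\wt E^\infty$ with $h\rho=\sigma h$. Every finite prefix of $z$ is
$n$-visible for large $n$, so $z$ is the concatenation of the recorded paths
$\lambda$. Hence $h$ is injective. The map $\rho$ sends each term of
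\eqref{equ:partition} onto a whole summand of $Z$, so every cylinder set has a
nonempty compact preimage. Hence $h$ is surjective. As $h$ maps each compact summand
of $Z$ onto the corresponding $(v,i)\wt E^\infty$, it is a homeomorphism. In
particular it identifies $\partial E$ with $U_E$.

Under this identification, \eqref{equ:rho} shows that $G_{a,b}\subseteq G(U_E)$ is
the disjoint union of the sets
\begin{equation}\label{equ:cover}
\{(\mu z,\ a-b,\ \nu z)\mid z\in Z_{v,i}\},
\end{equation}
where $\mu$ is $a$-visible, $\nu$ is $b$-visible, $r(\mu)=r(\nu)=v$, and
$a-|\mu|=b-|\nu|=i$. Each of these sets is open both in $G(U_E)$ and in $G_E$, and
in both it has the topology of $Z_{v,i}$. They also cover $G_E$. For given $\mu$
and $\nu$ with the same range, \eqref{equ:visible} and \eqref{equ:rho} give
\[
\rho^{n+|\mu|}(\mu z,0)=\rho^n(z,0)=\rho^{n+|\nu|}(\nu z,0)
\]
for large $n$. Thus the sets \eqref{equ:cover} form a common open cover of the two
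groupoids, which proves (i).

By (i) and \eqref{equ:steinberg}, the graded ring $L_k(E)$ is isomorphic to
$\bigoplus_{v,v'\in E^0}vL_k(\wt E)v'$, with $v$ going to $v$. This gives a fully
faithful functor $\Proj(L_k(E))\to\Proj(L_k(\wt E))$ commuting with $T$. Each vertex
$(v,i)$ is the range of a path in $\wt E$ from $(v,0)$, namely the one whose edges
correspond to paths $\lambda$ of length zero. So $(v,i)L_k(\wt E)$ is a summand of a
shift of $vL_k(\wt E)$. Since idempotents split in both categories, the functor is
an equivalence.
\end{proof}

\section{The Graded Isomorphism Theorem}\label{sec:main}

We can now prove the main result.

\begin{thm}[The graded ring determines the graded groupoid]\label{thm:main}
For countable graphs $E$ and $F$ the following are equivalent.
\begin{enumerate}
\item For some fields $k$ and $k'$, the graded rings $L_k(E)$ and $L_{k'}(F)$ are
isomorphic.
\item The graded groupoids $G_E$ and $G_F$ are isomorphic.
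\item For every commutative unital ring $R$ with involution there is a graded,
diagonal-preserving $*$-algebra isomorphism $L_R(E)\cong L_R(F)$.
\item There is a gauge-equivariant, diagonal-preserving $*$-isomorphism
$C^*(E)\cong C^*(F)$.
\end{enumerate}
\end{thm}
\begin{proof}
The equivalence of (ii) and (iv) is a theorem of Carlsen and Rout \cite{CR}. The
implication (ii)$\Rightarrow$(iii) follows from \eqref{equ:steinberg}, and
(iii)$\Rightarrow$(i) is clear. We prove (i)$\Rightarrow$(ii).

Identify the two graded rings, call the result $L$, and put $\bfA=\Proj(L)$. By
Example~\ref{exa:presentation} and Proposition~\ref{prop:desing}(ii), the category
$\bfA$ has presentations $I$ by $\wt E$ and $J$ by $\wt F$ such that
\[
Ik_v\cong vL\quad(v\in E^0),\qquad Jk'_w\cong wL\quad(w\in F^0).
\]
Take the bridge of Proposition~\ref{prop:bridge} and its space of tilings $\Omega$.
For each $v\in E^0$ put $c_v=c_{v,i_0(v)}$, and let
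\[
\Omega_0=\coprod_{v\in E^0}\Omega_{c_v}.
\]
This is a countable union of pieces for each of the two charts of
Proposition~\ref{prop:tilings}. It thus defines a chart $\Omega_0^E$ over $\wt E$
and a chart $\Omega_0^F$ over $\wt F$, and these have the same groupoid. Exactly one
infinite $P$-path starts at $c_v$, and it has type $v$. So $\Omega_0^E$ is the chart
$U_E$.

We compute the scale of $\Omega_0^F$. Write $c_v=(k_v,W,\theta)\in\bfC_n$. By
Propositions~\ref{prop:bridge} and~\ref{prop:tilings}, the set $\Omega_{c_v}$
consists of $\dim W_w$ pieces with vertex $w$ for each $w\in\wt F^0$, all with offset
$n$. Its class is therefore
\begin{equation}\label{equ:class}
[\Omega_{c_v}]=[T^{-n}JW]=[Ik_v]=[vL].
\end{equation}
Hence the scale of $\Omega_0^F$ consists of the summands of the classes
$\sum_{v\in S}[vL]$ with $S\subseteq E^0$ finite. The finite sums of distinct
vertices of $E$ are local units for $L$, so this scale is
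\[
\{[\epsilon L]\mid\epsilon\in L\text{ an idempotent of degree }0\}.
\]
For the same reason, this set is the scale of $U_F$.
Propositions~\ref{prop:desing}, \ref{prop:tilings} and~\ref{prop:charts} now give
\[
G_E\cong G(U_E)=G(\Omega_0^E)=G(\Omega_0^F)\cong G(U_F)\cong G_F.\qedhere
\]
\end{proof}

\begin{rmk}
The $*$-isomorphism produced by the proof depends on the choice of tiles, and we do
not claim that it is conjugate to the given ring isomorphism. By \eqref{equ:class}
and the last assertion of Proposition~\ref{prop:charts}, however, the two have the
same effect on the classes $[vL]$. They therefore induce the same map on graded
Grothendieck groups.
\end{rmk}

For the Morita version, let $\Lambda=\bbZ\times\bbN$. For a graded groupoid $G$, let
$G^\Lambda$ be the product of $G$ with the discrete pair groupoid on $\Lambda$, where
$(g,(m,a),(n,b))$ has degree $\deg g+m-n$.

\begin{thm}[Characterization of graded Morita equivalence]\label{thm:morita}
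Let $E$ and $F$ be countable graphs and $k$ a field. Then $L_k(E)$ and $L_k(F)$ are
graded Morita equivalent if and only if $G_E^\Lambda\cong G_F^\Lambda$ as graded
groupoids. In particular the condition does not depend on $k$.
\end{thm}
\begin{proof}
A graded Morita equivalence again provides one category $\bfA$ with presentations by
$\wt E$ and $\wt F$. Form $\Omega_0$ as above. For any chart $\Omega'$, let
$\Omega'\times\Lambda$ be the chart in which the offsets of the copy indexed by
$(m,a)$ are increased by $m$. Its groupoid is $G(\Omega')^\Lambda$. Every object of
$\bfA$ is a summand of a finite sum of shifts of the objects $Ik_v$ with $v\in E^0$,
and the same holds for the objects $Jk_w$ with $w\in F^0$. By \eqref{equ:class}, both
$\Omega_0^F\times\Lambda$ and $U_F\times\Lambda$ thus have scale $\Iso(\bfA)$.
Proposition~\ref{prop:charts} gives
\[
G_E^\Lambda\cong G(\Omega_0^F\times\Lambda)\cong G(U_F\times\Lambda)\cong G_F^\Lambda .
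\]
Conversely, $A_k(G_E^\Lambda)$ is the ring of finitely supported
$\Lambda\times\Lambda$ matrices over $L_k(E)$, with shifted grading. This ring is
graded Morita equivalent to $L_k(E)$, and similarly for $F$.
\end{proof}

\begin{examp}\label{exa:debruijn}
For infinite graphs, bridges cannot be replaced by shift equivalences of finite lag.
Let $E$ be a countably infinite disjoint union of graphs with one vertex and two
loops. Let $F=\coprod_{n\geq1}F_n$, where $F_n$ is the de Bruijn graph whose vertices
and edges are the binary words of lengths $n$ and $n+1$. Each $F_n^\infty$ is
conjugate to the one-sided full $2$-shift, so $G_E\cong G_F$.

Let $A$ and $B$ be the adjacency matrices, so that $A$ is twice the identity. A shift
equivalence of lag $l$ would provide row-finite matrices with $AR=RB$ and $SR=B^l$,
whence $B^{l+1}=SAR=2B^l$. This is impossible, since for $n>l$ the block of $B^{l+1}$
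belonging to $F_n$ is a nonzero matrix of zeros and ones.
\end{examp}

\section{Free Monads and the Ungraded Classification}\label{sec:ungraded}

In this final section we forget the grading. For $m\geq0$ let $E_m$ be the graph with
vertices $v_1,v_2,v_3$ and adjacency matrix
\[
A_m=\begin{pmatrix}1&1&m\\0&2&1\\0&0&1\end{pmatrix}.
\]
Examples of this kind were found by Eilers, Restorff, Ruiz and S{\o}rensen
\cite{ERRSgeo} in their study of graph moves, and the $C^*$-algebraic half of the next
theorem is due to them. Our contribution is the algebraic half. It rests on the fact
that the ring remembers the direction of the loop at $v_1$.

\begin{thm}[Stable isomorphism does not imply Morita equivalence]\label{thm:ungraded}
The $C^*$-algebras $C^*(E_0)$ and $C^*(E_2)$ are stably isomorphic. For every field
$k$, the rings $L_k(E_m)$, $m\geq0$, are pairwise not Morita equivalent.
\end{thm}
\begin{proof}
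By \cite{ERRS}, unital graph $C^*$-algebras are stably isomorphic if their ordered
reduced filtered $K$-theories, taken over the gauge-invariant ideals, are isomorphic.
For $E_m$ these ideals correspond to the sets
$\emptyset\subset\{v_3\}\subset\{v_2,v_3\}\subset E_m^0$. The invariant is computed
from the map $A_m-1$ on row vectors in $\bbZ^3$, filtered by these sets. It consists of
kernels and cokernels on the subquotients and the maps of the snake lemma, with
positive cones generated by the vertices. We have
\[
\begin{pmatrix}-1&2&0\\0&1&0\\0&0&1\end{pmatrix}(A_2-1)=A_0-1 .
\]
This is an isomorphism of filtered two-term complexes which is the identity on the
codomain. It therefore induces an isomorphism of the invariants fixing all vertex
classes, and the first assertion follows.

Now let $R=L_k(E_m)$. By Ara--Moreno--Pardo \cite{AMP}, the monoid of finitely
generated projective right $R$-modules is generated by the classes $a_i=[v_iR]$, subject
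only to
\[
a_1=a_1+a_2+ma_3,\qquad a_2=2a_2+a_3 .
\]
The coefficient of $a_1$, which we call the {\em rank}, is the only surjective
homomorphism to $\bbN$. The only indecomposable class is $a_3$. On the classes of rank
zero there is a unique homomorphism $\chi$ to $\bbZ$ with $\chi(a_3)=1$, and it has
$\chi(a_2)=-1$. Hence the rank and $\chi$ are preserved by any Morita equivalence between
the rings in question.

Let $M$ be finitely generated projective of rank one, and let $M^\circ$ be the sum of the
images in $M$ of all maps from projectives of rank zero. Thus $M^\circ=M\mathfrak a$,
where $\mathfrak a$ is the ideal generated by $v_2$ and $v_3$. Call a submodule
{\em bounded} if it lies in a finitely generated submodule of $M^\circ$. An endomorphism
$x$ of $M$ acts on the lattice of submodules, and the free monad on this action is
\[
N\mapsto\sum_{i\geq0}x^iN .
\]
Call $x$ {\em tame} if this monad preserves boundedness. The kernel of a surjective
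endomorphism of $M$ is projective of rank zero, so the set
\[
S_m=\{\chi(\ker x)\mid M\text{ of rank one},\ x\co M\to M\text{ tame and surjective}\}
\]
is defined, and it is preserved by Morita equivalence. We finish by showing that
$S_m=(m-1)\bbN$.

Suppose first that $x$ and $y$ induce the same endomorphism of $M/M^\circ$. Then
$N_0=(x-y)M$ is bounded. A submodule containing $N_0$ is $x$-stable if and only if it is
$y$-stable, so $\sum y^iN\subseteq\sum x^i(N+N_0)$. By symmetry, $x$ is tame if and only
if $y$ is tame. Moreover, since $M$ is finitely generated projective, $x-y$ factors as
$\beta\alpha$ through a projective $M'$ of rank zero. The maps $(x,\beta)$ and
$(y,\beta)$ from $M\oplus M'$ to $M$ then differ by an automorphism of $M\oplus M'$. If
$x$ and $y$ are surjective, the kernels of these maps are isomorphic to
$\ker x\oplus M'$ and $\ker y\oplus M'$. Therefore $\chi(\ker x)=\chi(\ker y)$.

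Write $M=v_1R\oplus M''$ with $M''$ of rank zero. Let $c$ be the loop at $v_1$ and put
$q=v_1-cc^*$. Then
\[
qR\cong v_2R\oplus(v_3R)^m,\qquad
M^\circ=\Big(\bigoplus_{i\geq0}c^iqR\Big)\oplus M'',\qquad
M/M^\circ\cong k[t,t^{-1}],
\]
where $t$ is the image of $c$. Left multiplication by $c$ maps the summand $c^iqR$
isomorphically onto the next one. Left multiplication by $c^*$ maps it onto the previous
one and annihilates $qR$.

A surjective endomorphism $x$ of $M$ induces multiplication by a unit $\lambda t^n$ on
$M/M^\circ$, with $\lambda\in k^\times$. If $n>0$, then $x$ induces the same map as
$\lambda c^n\oplus1$. The latter is not tame, because the iterates of $qR$ meet infinitely
many summands. So $x$ is not tame. If $n\leq0$, then $x$ induces the same map as
$y=\lambda(c^*)^{|n|}\oplus1$. This endomorphism is tame and surjective, with kernel
$\bigoplus_{i<|n|}c^iqR$. So $x$ is tame and $\chi(\ker x)=|n|(m-1)$. Every $n\leq0$
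occurs, and we conclude that $S_m=(m-1)\bbN$. These sets are distinct for distinct $m$.
\end{proof}

\end{document}
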